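\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[The sharp dimension of removable singular sets]{The sharp dimension of removable singular sets for nonnegative scalar curvature}
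\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^n$, $n\ge3$, be a closed enlargeable manifold, for instance $\T^n\#M_0$ with $M_0$ arbitrary. We prove that a uniformly Euclidean metric on $M$ is flat and extends smoothly if it is smooth with nonnegative scalar curvature outside a closed set of zero $(n-3+\frac2n)$-dimensional Hausdorff measure. The exponent is optimal: every closed manifold carries uniformly Euclidean metrics of positive scalar curvature outside Cantor sets of dimension arbitrarily close to $n-3+\frac2n$. The main step in the rigidity theorem is to derive an $L^2$ Hessian estimate, and hence the $\RCD(0,n)$ condition, from the scalar curvature bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of Schoen-Yau \cite{SY79} and Gromov-Lawson \cite{GL80,GL83}, a smooth metric of nonnegative scalar curvature on the torus $\T^n$ is flat. The natural setting for this rigidity is the class of enlargeable manifolds. A closed manifold $M^n$ is \emph{enlargeable} if, for every $\epsilon>0$, some oriented Riemannian covering of $M$ admits a smooth $\epsilon$-Lipschitz map to the unit sphere $\mathbb S^n$ which is constant outside a compact set and has nonzero degree. We allow infinite coverings and impose no spin condition. In particular, $\T^n\#M_0$ is enlargeable for every closed $M_0$.

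This paper asks how large a singular set this rigidity can tolerate. Fix a smooth metric $g_0$ on $M$. A measurable metric $g$ is \emph{uniformly Euclidean}, or $L^\infty$, if
\[
\Lambda^{-1}g_0\le g\le\Lambda g_0\quad\text{a.e.}
\]
for some $\Lambda\ge1$. We assume that $g$ is smooth outside a closed set $S$, and impose curvature conditions only on $\Omega:=M\setminus S$. Cone angles larger than $2\pi$ destroy rigidity in codimension two \cite{LM}. In higher codimension, Schoen proposed the following.

\begin{conj}[{\cite[Conjecture 1.5]{LM}}]\label{conj}
Let $M$ be closed with nonpositive Yamabe invariant, and let $S$ be a closed submanifold of codimension at least three. A uniformly Euclidean metric which is smooth with $\Sc_g\ge0$ on $M\setminus S$ extends to a smooth Ricci flat metric.
\end{conj}

Li-Mantoulidis \cite{LM} settled the case $n=3$. Cecchini-Frenck-Zeidler \cite{CFZ} found counterexamples for $n\ge8$, and observed that one must in any case allow the smooth structure to change along $S$. Dai-Wang-Wang-Wei \cite{DWWW} introduced RCD spaces into the problem. They proved the conjecture for $\T^n\#M_0$, $n\geq 4$, when $n\le7$ or $M_0$ is spin, the codimension of $S$ is at least $\max(4,\frac n2+1)$, and $S$ is suitably located with respect to the connected sum.

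More recent work allows fractal singular sets, and two exponents appear in it:
\[
n-3+\frac1{n-1}\ <\ D_n:=n-3+\frac2n .
\]
Bi-Zhu \cite[Theorem D]{BZ} ruled out positive scalar curvature on enlargeable manifolds, and on more general singular spaces, when the Assouad dimension of $S$ is less than $D_n$. They obtained flatness when it is less than $n-3+\frac1{n-1}$. This contains Conjecture \ref{conj} for enlargeable manifolds. Wang-Wang-Xie \cite{WWX} independently proved the conjecture for $\T^n$ by index theory. They also treat closed sets of small Hausdorff dimension under a hypothesis on fundamental groups, and they remove the singularity when the Minkowski dimension is at most $n-3+\frac1{n-1}$. The same two exponents govern the inequality and the rigidity in the positive mass theorem of Khuri-Wang-Wang \cite{KWW}. The smaller one is also the threshold in the RCD extension theorem of Antonelli-Sz\'ekelyhidi \cite{AS}, up to a gain depending on $\Lambda$.

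Our main result is that full rigidity holds up to the larger exponent, with the size of $S$ measured by Hausdorff measure.

\begin{thm}\label{thm-main}
Let $M^n$, $n\ge3$, be a closed connected enlargeable manifold. Let $g$ be a uniformly Euclidean metric on $M$ which is smooth outside a closed set $S$. Suppose that
\[
\cH^{\,n-3+\frac2n}(S)=0\qquad\text{and}\qquad \Sc_g\ge0\ \text{ on } M\setminus S .
\]
Then $(M,g)$ is isometric to a closed flat manifold, and $g$ extends smoothly over $S$ after a possible change of smooth structure along $S$. If $M=\T^n\#M_0$, then $(M,g)$ is a flat torus.
\end{thm}

Nothing is assumed about the regularity, topology or position of $S$. Theorem \ref{thm-main} answers, for uniformly Euclidean metrics, the question in \cite{BZ} whether Assouad dimension can be replaced by Hausdorff dimension. The two can be far apart, since a countable compact set may have Assouad and Minkowski dimension $n$.

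Bi-Zhu point out that $D_n$ is suggested by the model $d\rho^2+\rho^{4/n}g_{\T^{n-1}}$. That metric is not uniformly Euclidean, so one could still hope that in our class any codimension greater than two suffices. This is false, and $D_n$ is the exact threshold.

\begin{thm}\label{thm-sharp}
Let $M^n$, $n\ge3$, be any closed manifold and let $\epsilon>0$. There are a Cantor set $S\subset M$, of Hausdorff, Minkowski and Assouad dimension less than $n-3+\frac2n+\epsilon$, and a uniformly Euclidean metric on $M$ which is smooth and satisfies $\Sc\ge1$ on $M\setminus S$.
\end{thm}

\begin{rmrk}
The two theorems determine the critical dimension. They do not decide the case of sets of dimension exactly $D_n$ with $\cH^{D_n}(S)>0$. In our examples, $\Lambda$ depends on $\epsilon$.
\end{rmrk}

The earlier rigidity proofs first show that $g$ is Ricci flat on $\Omega$, and then use only the Ricci bound to control eigenfunctions or harmonic functions near $S$. The second step is the source of the exponent $n-3+\frac1{n-1}$. We use the topology of $M$ in that step too.

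\begin{thm}\label{thm-hess}
Under the hypotheses of Theorem \ref{thm-main}, every $u\in W^{1,2}(M)$ with $\Delta u\in L^2(M)$ satisfies
\begin{equation}\label{eq-hess}
\int_{\Omega}|\Hess u|^2\,d\mu_g\le\int_M(\Delta u)^2\,d\mu_g .
\end{equation}
\end{thm}

Once this is known, the argument of \cite{DWWW} applies (see also Honda-Sun \cite{HS}) and gives the following.

\begin{thm}\label{thm-RCD}
Let $g$ be a uniformly Euclidean metric on a closed connected $n$-manifold, $n\geq 3$, smooth outside a closed set $S$ with $\cH^{n-2}(S)=0$. If \eqref{eq-hess} holds for all $u\in W^{1,2}(M)$ with $\Delta u\in L^2(M)$, then $(M,d_g,\mu_g)$ is an $\RCD(0,n)$ space.
\end{thm}

To prove Theorem \ref{thm-hess}, we suppose that $u$ violates \eqref{eq-hess} and construct a graph of prescribed mean curvature in $M\times\R$. Away from $S$ it is close to the graph of a small multiple of $u$, and the failure of \eqref{eq-hess} makes its weighted scalar curvature positive. Near $S$ it rises so high that the singular set can be discarded. This contradicts the cube inequality of Gromov \cite{Gro}, which Bi-Zhu \cite{BZ} proved in all dimensions.

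Several tools come from earlier work. Conformal deformation of weighted scalar curvature by potentials concentrated near $S$ is used in \cite{BW,BZ,KWW,WWX}, and shielding by a function that blows up goes back to Lesourd-Unger-Yau \cite{LUY}. The curvature identity for graphs is a weighted form of that of Schoen-Yau \cite{SY81}. Prescribed mean curvature deformations of this kind appear in \cite{OAI,Bi,WZhu}, and Wang-Zhang \cite{WZ} obtain Hessian bounds from minimal graphs in their work on stability of the positive mass theorem. What is new here is a shield that works under the Hausdorff measure hypothesis, its use to prove \eqref{eq-hess} across the singular set, and the examples.

Section \ref{sec-rigid} contains the proofs of Theorems \ref{thm-main}, \ref{thm-hess} and \ref{thm-RCD}. Theorem \ref{thm-sharp} is proved in Section \ref{sec-sharp}, which is independent of the rest. The facts we need about graphs are proved in Appendix \ref{sec-app}.

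\section{Rigidity via a Hessian estimate and RCD}\label{sec-rigid}

\subsection{Uniformly Euclidean metrics and RCD spaces}
Unless stated otherwise, balls $B_r(x)$ and Hausdorff measures refer to $g_0$. Throughout this section $\cH^{n-2}(S)=0$. This follows from $\cH^{D_n}(S)=0$, because $D_n<n-2$.

\begin{lem}\label{lem-cutoff}
For every neighborhood $N$ of $S$ and every $\delta>0$ there is $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$, $\zeta=1$ outside $N$, and $\int_M(|\nabla\zeta|+|\nabla\zeta|^2)\,d\mu_g<\delta$.
\end{lem}

\begin{proof}
Cover $S$ by finitely many balls $B_{r_i}(x_i)$, $x_i\in S$, with $\sum r_i^{n-2}$ small. Take the minimum of the standard cut-off functions of the annuli $B_{2r_i}(x_i)\setminus B_{r_i}(x_i)$, and mollify it.
\end{proof}

Hence $C_c^\infty(\Omega)$ is dense in $W^{1,2}(M)$, and nonnegative functions have nonnegative approximations. Since $\cH^{n-1}(S)=0$, almost every line in a given direction of a chart misses $S$. It follows that $W^{1,2}(\Omega)=W^{1,2}(M)$, and that the length metric of $(\Omega,g)$ is bi-Lipschitz to $d_{g_0}$. We write $d_g$ for its extension to $M$.

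The Sobolev space of $(M,d_g,\mu_g)$ is the usual $W^{1,2}(M)$, with energy $\int|\nabla u|_g^2\,d\mu_g$, and $\Delta$ denotes the associated Laplacian. We use the following criterion of Honda \cite[Corollary 3.10]{Honda}, in the form given by Sz\'ekelyhidi \cite[Corollary 8]{Sz}; see also \cite[Section 2]{AS}.

\begin{thm}\label{thm-Honda}
Let $X$ be the metric completion of an $n$-dimensional Riemannian manifold $\Omega$ with $\Ric\ge0$, equipped with the Riemannian measure. Suppose that $X$ is compact and that:
\begin{enumerate}[$(1)$]
\item there are $\zeta_j\in C_c^\infty(\Omega;[0,1])$, eventually equal to $1$ on each compact subset of $\Omega$, with $\int|\nabla\zeta_j|^2\to0$;
\item each $u\in W^{1,2}(X)$ with $|\nabla u|\le1$ has a $1$-Lipschitz representative;
\item the inclusion $W^{1,2}(X)\subset L^2(X)$ is compact;
\item all eigenfunctions of the Laplacian are Lipschitz.
\end{enumerate}
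Then $X$ is an $\RCD(0,n)$ space.
\end{thm}

For $(M,d_g,\mu_g)$, condition (1) is Lemma \ref{lem-cutoff}, condition (2) follows from the definition of $d_g$, and condition (3) is Rellich's theorem for $g_0$.

\subsection{Weighted scalar curvature and graphs}
The weighted scalar curvature of a metric $g$ with measure $e^fd\mu_g$ is
\[
P(g,f):=\Sc_g-2\Delta f-|\nabla f|^2 .
\]
Thus $P(g,2\log\varphi)=\Sc_g-4\Delta\varphi/\varphi$. Our only global input on scalar curvature is the cube inequality.

\begin{thm}[{Bi-Zhu \cite[Theorem B]{BZ}; see also \cite{Bi}}]\label{thm-cube}
Let $(Y^n,\gamma)$ be a compact oriented smooth Riemannian manifold with boundary, and let $\phi\in C^\infty(Y)$. Let $G:Y\to\R^n$ be smooth with $|\nabla G_i|\le2$ for all $i$. If $G(\partial Y)$ misses $[-L,L]^n$ and $\deg(G,Y,0)\ne0$, then
\[
\min_Y P(\gamma,\phi)\le 8\pi^2n/L^2 .
\]
\end{thm}

To match this with \cite{BZ}, take the base there to be a point and the parameter to be $\lambda=-1$. Their theorem then bounds the minimum of $\Sc-2\Delta\phi-\frac n{n+1}|\nabla\phi|^2\ge P$ by $8\pi^2\sum\ell_i^{-2}$, where $\ell_i$ is the distance between the preimages of the $i$-th pair of opposite faces under a map of nonzero degree to a cube. Truncating each $G_i$ smoothly at $\pm L$ gives such a map with $\ell_i\ge L$.

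We shall deform the pair $(g,f)$ in two ways. The first is conformal. Put
\[
a=\frac n{n-2},\qquad b=\frac4{n-2},\qquad \cL=\Delta+\frac1a\langle\nabla f,\nabla\,\cdot\,\rangle ,
\]
and note that
\begin{equation}\label{eq-exponents}
a-\frac b2=1,\qquad D_n=n-2-\frac1a .
\end{equation}
For $w>0$, let $\hat g=w^bg$ and $\hat f=f-\log w$. The identities $w^b\Sc_{\hat g}=\Sc_g-\frac{4(n-1)}{n-2}\frac{\Delta w}w$ and $w^b\Delta_{\hat g}=\Delta+2\langle\nabla\log w,\nabla\,\cdot\,\rangle$ give
\begin{equation}\label{eq-conf}
P(\hat g,\hat f)=w^{-b}\Big(P(g,f)-2a\frac{\cL w}{w}\Big)+|\nabla\log w|_{\hat g}^2 .
\end{equation}
This is a case of \cite[Lemma 2.1]{BZ}. The last term will be essential.

The second deformation passes to a graph. Let $\gamma$ be a smooth metric and let $\phi,t$ be smooth functions on $M$. With derivatives taken in $\gamma$, put
\begin{gather*}
W=\sqrt{1+|\nabla t|^2},\qquad H=H[t]=e^{-\phi}\dv\Big(e^\phi\frac{\nabla t}W\Big),\\
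\gamma_t=\gamma+dt^2,\qquad\phi_t=\phi-\log W .
\end{gather*}
Let $A=W^{-1}\Hess t$ be the second fundamental form of the graph of $t$, and set
\[
\cE[t]=|A|_{\gamma_t}^2+H^2+\frac2W\langle\nabla H,\nabla t\rangle .
\]
The next three lemmas are proved in Appendix \ref{sec-app}.

\begin{lem}\label{lem-graph}
$P(\gamma_t,\phi_t)\ge P(\gamma,\phi)+\cE[t]$.
\end{lem}

\begin{lem}\label{lem-solve}
Let $k\in C^\infty(M)$, and let $\Psi\in C^\infty(\R)$ satisfy $\inf\Psi'>0$ and $\Psi(z)=z$ for $z\le\frac34$. The equation
\begin{equation}\label{eq-pmc}
H[t]=\Psi(t)-k
\end{equation}
has a smooth solution on $M$, with the following properties.
\begin{enumerate}[$(1)$]
\item $\Psi(t)\ge\min k$.
\item If $r$ is less than the injectivity radius of $\gamma$, and $k\ge K$ on the $\gamma$-ball of radius $r$ about $x$, then $\Psi(t(x))\ge K-C(\gamma,\phi,r)$.
\item For each $\Lambda_1\ge1$ there is $c_1=c_1(g_0,\Lambda_1)>0$ such that the following holds. Let $0<s\le\frac14$ and $0<r\le\min(s,c_1)$. Let $\zeta\in C^\infty(M;[0,1])$ equal $1$ on $B_r(x)$ and satisfy $\int|\nabla\zeta|_{g_0}d\mu_{g_0}<c_1sr^n$. If
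\[
k\le s,\qquad \Lambda_1^{-1}g_0\le\gamma\le\Lambda_1g_0,\qquad|\phi|\le\Lambda_1\qquad\text{on }\supp\zeta,
\]
then $t(x)\le3s$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem-linear}
Let $q\in C_c^\infty(\Omega)$, let $s_j\downarrow0$, and let $(\gamma_j,\phi_j)\to(g,0)$ in $C^\infty_{\rm loc}(\Omega)$. Suppose that on each compact subset of $\Omega$, for large $j$, the smooth functions $t_j$ satisfy $|t_j|\le3s_j$ and $H[t_j]=t_j-s_jq$ with respect to $(\gamma_j,\phi_j)$. Then $t_j/s_j\to(1-\Delta)^{-1}q$ in $C^\infty_{\rm loc}(\Omega)$.
\end{lem}

\subsection{Shielding the singular set}
In this subsection $\cH^{D_n}(S)=0$, and $f$ is a bounded function which is smooth on $\Omega$. The operator $\cL=e^{-f/a}\dv(e^{f/a}\nabla\,\cdot\,)$ is in divergence form with bounded measurable coefficients, and is uniformly elliptic. Hence the kernel of $\cG=(1-\cL)^{-1}$ is bounded above and below by positive multiples of $d_{g_0}(x,y)^{2-n}$; see \cite{LSW,SC}. For $\varrho\in C^\infty(M)$, the function $\cG\varrho$ is continuous on $M$ and smooth on $\Omega$.

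\begin{lem}\label{lem-potential}
Let $N$ be an open neighborhood of $S$, and let $K,T,\delta>0$. There are finitely many balls $B_i=B_{r_i}(x_i)$ covering $S$, with $\overline{2B_i}\subset N$, and a smooth $\varrho\ge0$ supported in $N$, such that
\[
\cG\varrho\le\delta\ \text{ outside }N,\qquad \cG\varrho\ge Kr_i^{-1/a}>T\ \text{ on }\overline{2B_i} .
\]
\end{lem}

\begin{proof}
Cover $S$ by finitely many balls centered on $S$ with $\sum r_i^{D_n}<\epsilon$. Let $\varrho=CK\sum r_i^{D_n-n}\psi_i$, where $0\le\psi_i\le1$ is supported in $2B_i$ and equals $1$ on $B_i$. For a suitable $C$ independent of the cover, the lower kernel bound gives $\cG\varrho\ge Kr_i^{D_n+2-n}=Kr_i^{-1/a}$ on $\overline{2B_i}$. As $\epsilon\to0$, the radii and the integral of $\varrho$ tend to zero. The upper kernel bound gives the remaining assertion.
\end{proof}

The next proposition is the main construction.

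\begin{prop}\label{prop-shield}
Let $V,q\in C_c^\infty(\Omega)$ with $|q|\le1$, let $\sigma>0$, and suppose that
\[
P(g,f)\ge3\sigma-V\quad\text{on }\Omega .
\]
Let $N$ be an open neighborhood of $S$ whose closure misses $\supp V\cup\supp q$. Let $0<s\le\frac14$, $\delta>0$ and $\lambda_*,R\ge1$. Then there are a smooth metric $\gamma$ and smooth functions $\phi,t$ on $M$ with the following properties.
\begin{enumerate}[$(1)$]
\item Outside $\overline N$ we have $\gamma=w^bg$ and $\phi=f-\log w$, where $1\le w\le1+\delta$ and $\cL w=w-1$. Moreover $|t|\le3s$ and $H[t]=t-sq$ there.
\item $\{t\le R\}\subset\Omega$ and $\{t\ge1\}\subset N$. We have $\gamma\ge g$ on $\{t\le R\}$, and $\gamma\ge\lambda_*^2g$ on $\{1\le t\le R\}$.
\item $P(\gamma_t,\phi_t)\ge\sigma$ on $\overline N\cap\{t\le R\}$, and $P(\gamma_t,\phi_t)\ge\sigma-V+\cE[t]$ outside $\overline N$.
\end{enumerate}
\end{prop}

\begin{proof}
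We first fix some constants. Decrease $\delta$ so that $\delta\le1$ and
\begin{equation}\label{eq-delta}
z^{-b}(3\sigma-V-2a\delta)\ge2\sigma-V\qquad\text{for all }z\in[1,1+\delta].
\end{equation}
Let $T=\lambda_*^{2/b}$, choose $c\ge2$ with $(c-1)^2\ge2\sigma+2a$, and put $T_1=T+c+5$. Fix a smooth nondecreasing function $\theta$ with $\theta(z)=0$ for $z\le T+4$ and $\theta(z)=z+c$ for $z\ge T_1$. Choose $C_*$ so that
\begin{equation}\label{eq-Cstar}
2aC_*T_1^{-1-b}\ge2\sigma+2a+\max_{1\le z\le T_1}\big(z\theta'(z)\big)^2 .
\end{equation}

\smallskip\noindent\emph{Step 1. The conformal factor.}
We make four choices, in the following order.

(i) Choose a smooth $\varrho_0$ supported in $N$, with $0\le\varrho_0\le C_*$, which equals $C_*$ on an open neighborhood $N_0$ of $S$. We take the volume of its support so small that $u_0=\cG\varrho_0\le\delta/3$ on $M$.

(ii) By Lemma \ref{lem-potential}, choose $u_1=\cG\varrho_1$, with $\varrho_1\ge0$ supported in $N_0$, such that $u_1\le\delta/3$ outside $N_0$ and $u_1>T$ on an open neighborhood $N_1\subset N_0$ of $S$. Let $\chi$ be smooth, concave and nondecreasing, with $\chi(z)=z$ for $z\le T$ and $\chi\le T+1$.

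(iii) Choose $\Lambda_1$ so that the bounds on $(\gamma,\phi)$ in Lemma \ref{lem-solve}(3) hold for $(z^bg,f-\log z)$ whenever $1\le z\le T+3$. Choose an open neighborhood $N_2$ of $S$ and $0<r\le\min(s,c_1)$ so that $B_r(x)\cap N_2=\emptyset$ for all $x\notin N_1$. By Lemma \ref{lem-cutoff}, choose $\zeta\in C_c^\infty(\Omega;[0,1])$, equal to $1$ outside $N_2$, with $\int|\nabla\zeta|_{g_0}d\mu_{g_0}<c_1sr^n$. Put $N_3=M\setminus\supp\zeta$.

(iv) Let $K^a=16\sqrt\Lambda$. By Lemma \ref{lem-potential}, choose $u_2=\cG\varrho_2$, with $\varrho_2\ge0$ supported in $N_3$, and balls $B_i$ covering $S$, such that $\overline{2B_i}\subset N_3$,
\[
u_2\le\delta/3\ \text{ outside }N_3,\qquad u_2\ge w_i:=Kr_i^{-1/a}>T_1\ \text{ on }\overline{2B_i}.
\]

Now set
\[
w=1+u_0+\chi(u_1)+u_2,\qquad\hat g=w^bg,\qquad\hat f=f-\log w,\qquad X=|\nabla\log w|_{\hat g}.
\]
Then $w\le1+\delta$ outside $N_0$, $w>T$ on $N_1$, and $w\le T+3$ outside $N_3$. Concavity gives $\chi(z)\ge z\chi'(z)$ for $z\geq 0$, and hence $(1-\cL)\chi(u_1)\ge0$. Therefore $(1-\cL)(w-1)\ge\varrho_0$ on $\Omega$, and both sides vanish outside $\overline N$. By \eqref{eq-conf} and \eqref{eq-delta},
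\begin{equation}\label{eq-Phat}
P(\hat g,\hat f)-X^2\ge
\begin{cases}
2\sigma-V&\text{outside }N_0,\\
-2a+2aC_*w^{-1-b}&\text{on }N_0\setminus S.
\end{cases}
\end{equation}

\smallskip\noindent\emph{Step 2. The shielding function.}
On $\overline{2B_i}$ define
\[
h_i=\frac{8\sqrt\Lambda\,w_i^{-b/2}}{d_{g_0}(\,\cdot\,,B_i)},
\]
with the value $+\infty$ on $\overline{B_i}$. Since $w\ge w_i$ there, $|\nabla h_i|_{\hat g}\le h_i^2/8$ wherever $h_i$ is finite. On $\partial(2B_i)$, by \eqref{eq-exponents},
\[
h_i=8\sqrt\Lambda\,w_i^{-b/2}(w_i/K)^a=w_i/2<\theta(w).
\]
This is where the value of $D_n$ is used. For a constant $K_0\ge2c$, to be fixed in Step 3, let
\[
h=\min\big\{K_0,\ \max\{\theta(w),h_1,h_2,\dots\}\big\},
\]
where $h_i$ is counted only on $\overline{2B_i}$. The function $h$ is Lipschitz on $M$. It equals $K_0$ on $\bigcup B_i$ and vanishes near $M\setminus N_3$. We claim that
\begin{equation}\label{eq-shield}
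P(\hat g,\hat f)+(h-1)_+^2-2|\nabla h|_{\hat g}\ge2\sigma-V\quad\text{a.e. on }\Omega .
\end{equation}
Outside $N_0$ this is \eqref{eq-Phat}. On $N_0$ we have $V=0$, and at almost every point $h$ and its gradient agree with those of one of the competing functions. There are three cases.
\begin{itemize}
\item If $h=\theta(w)$ and $w\le T_1$, then $X^2-2|\nabla h|_{\hat g}=X^2-2w\theta'(w)X\ge-(w\theta'(w))^2$. The claim follows from \eqref{eq-Phat} and \eqref{eq-Cstar}.
\item If $h=\theta(w)=w+c$, then $X^2+(h-1)^2-2wX\ge(w+c-1)^2-w^2\ge(c-1)^2$.
\item If $h=h_i$ or $h=K_0$, then $h\ge2c$ and $(h-1)^2-2|\nabla h|_{\hat g}\ge(h-1)^2-h^2/4\ge(c-1)^2$.
\end{itemize}
In the last two cases we conclude from \eqref{eq-Phat} and $(c-1)^2\ge2\sigma+2a$.

\smallskip\noindent\emph{Step 3. The graph.}
Choose a compact set $S'\subset\bigcup B_i$ containing $S$ in its interior. Choose a smooth pair $(\gamma,\phi)$ on $M$ which agrees with $(\hat g,\hat f)$ outside $S'$. Take $r'$ below the injectivity radius of $\gamma$ so that the $\gamma$-balls of radius $r'$ centered on $S'$ lie in $\bigcup B_i$. None of this depends on $K_0$, so we may fix $K_0>C(\gamma,\phi,r')+2$, with $C$ as in Lemma \ref{lem-solve}(2).

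Mollify $h$, keeping its name. We obtain a smooth $h\ge0$ with $h=0$ outside $N_3$, $h\ge K_0-1$ on $\bigcup B_i$, and
\begin{equation}\label{eq-shield2}
P(\gamma,\phi)+(h-1)_+^2-2|\nabla h|_\gamma\ge\sigma-V\quad\text{on }M\setminus S'.
\end{equation}
Choose $\Psi$ as in Lemma \ref{lem-solve} with $\Psi(R)\le1$, and solve \eqref{eq-pmc} with $k=h+sq$.

Parts (1), (2) and (3) of that lemma give, respectively, $t\ge-s$ on $M$, $t>R$ on $S'$, and $t\le3s$ outside $N_1$. Together with Step 1, this proves assertions (1) and (2). On $\overline N\cap\{t\le R\}$ we have $H=\Psi(t)-h$ and $\Psi(t)\le1$. Since $\Psi'>0$, it follows that
\[
\cE[t]\ge(h-1)_+^2-2|\nabla h|_\gamma
\]
there. Outside $\overline N$ we have $h=0$. Assertion (3) now follows from Lemma \ref{lem-graph} and \eqref{eq-shield2}.
\end{proof}

\subsection{Proof of Theorems \ref{thm-hess}, \ref{thm-RCD} and \ref{thm-main}}

\begin{proof}[Proof of Theorem \ref{thm-hess}]
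Write $u=(1-\Delta)^{-1}q$ with $q\in L^2(M)$. If $q_j\to q$ in $L^2$, the corresponding functions and their Laplacians converge in $L^2$, and the left side of \eqref{eq-hess} is lower semicontinuous. So we may assume that $q\in C_c^\infty(\Omega)$ and $|q|\le1$. Suppose that \eqref{eq-hess} fails, its left side being possibly infinite.

\smallskip\noindent\emph{Step 1. The weight.}
On $\Omega$ put
\[
Q=|\Hess u|^2+(\Delta u)^2+2\langle\nabla\Delta u,\nabla u\rangle .
\]
Outside $\supp q$ we have $\Delta u=u$, so $Q\ge0$ there. As $\Delta u=u-q\in W^{1,2}(M)$,
\[
\int_\Omega Q\,d\mu_g=\int_\Omega|\Hess u|^2d\mu_g-\int_M(\Delta u)^2d\mu_g>0 .
\]
We can therefore choose $\psi\in C_c^\infty(\Omega;[0,1])$, equal to $1$ on $\supp q$, such that $V_0=\psi Q$ has mean value $\overline V>0$. Note that $V_0\le Q$.

Solve $4\Delta v=V_0-\overline V$ weakly on $M$. By De Giorgi-Nash-Moser theory \cite[Chapter 8]{GT}, $v$ is bounded. For small $s>0$ let
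\[
f=2\log(1+s^2v),\qquad V=s^2V_0,\qquad\sigma=s^2\overline V/4 .
\]
Since $\Sc_g\ge0$, we have $P(g,f)\ge s^2(\overline V-V_0)-Cs^4\ge3\sigma-V$ on $\Omega$.

\smallskip\noindent\emph{Step 2. The covering.}
For each small $s$, choose $L$ with $8\pi^2n/L^2<\sigma/2$. Take an oriented covering $\pi:\widehat M\to M$ and a sufficiently contracting map $\Phi:\widehat M\to\mathbb S^n$ as in the definition of enlargeability. Compose $\Phi$ with stereographic projection from its value at infinity, and multiply by $L$. This gives a smooth map $F$ to $\R^n$, defined near the compact closure of $U=\{|F|_\infty<3L\}$. It satisfies $|\nabla F_i|_g\le1$ on $\overline U\cap\pi^{-1}(\Omega)$, and has nonzero degree over $(-3L,3L)^n$.

The compact set $F(\overline U\cap\pi^{-1}(S))$ has measure zero, so it omits a point $p$ with $|p|_\infty<L$. Hence there are $0<\delta_0<L$ and an open neighborhood $N$ of $S$ such that
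\[
|F-p|_\infty\ge\delta_0\quad\text{on }\overline U\cap\pi^{-1}(N).
\]
Shrink $N$ so that it lies within distance $s$ of $S$ and its closure misses $\supp\psi$. Put $\lambda_*=2L/\delta_0$. Choose $R>1$ and a smooth function $\lambda:\R\to[1,\lambda_*]$ with
\[
\lambda=1\text{ on }(-\infty,1],\qquad\lambda=\lambda_*\text{ on }[R,\infty),\qquad0\le\lambda'\le\frac1{4L}.
\]
Apply Proposition \ref{prop-shield} with these data and $\delta=s$, to obtain $\gamma,\phi,t$.

\smallskip\noindent\emph{Step 3. Positivity.}
As $s\to0$, we have $f\to0$ in $C^\infty_{\rm loc}(\Omega)$. Also $w\to1$ in $C^\infty_{\rm loc}(\Omega)$, by Proposition \ref{prop-shield}(1) and interior estimates. Lemma \ref{lem-linear} then gives $t/s\to u$ in $C^\infty_{\rm loc}(\Omega)$, and so $s^{-2}\cE[t]\to Q$ uniformly on $\supp\psi$. Thus $\cE[t]\ge V-\sigma/2$ on $\supp\psi$ for small $s$. Outside $\overline N\cup\supp\psi$ we have $H=t$, and therefore $\cE[t]\ge0=V$. By Proposition \ref{prop-shield}(3), we can fix $s$ so that
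\begin{equation}\label{eq-positive}
P(\gamma_t,\phi_t)\ge\sigma/2\quad\text{on }\{t\le R\}.
\end{equation}

\smallskip\noindent\emph{Step 4. The contradiction.}
Lift everything to $\widehat M$, and define $G=\lambda(t)(F-p)$ on $\overline U$. On $\partial U$ we have $|G|_\infty\ge2L$. On $\overline U\cap\{t\ge R\}$, which lies over $N$, we have $|G|_\infty\ge\lambda_*\delta_0=2L$. Hence there is a compact smooth domain $Y\subset U\cap\{t<R\}$ containing $\{|G|_\infty\le L\}$ in its interior.

Since $G$ is a positive multiple of $F-p$, we have $\deg(G,Y,0)\ne0$. Proposition \ref{prop-shield}(2) and $|\nabla t|_{\gamma_t}\le1$ give
\[
|\nabla G_i|_{\gamma_t}\le\lambda(t)|\nabla F_i|_\gamma+4L\lambda'(t)\le2\quad\text{on }Y.
\]
Theorem \ref{thm-cube} and \eqref{eq-positive} now yield $\sigma/2\le8\pi^2n/L^2$, contrary to the choice of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-RCD}]
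For $u\in C_c^\infty(\Omega)$, the Bochner formula and \eqref{eq-hess} give
\[
\int_\Omega\Ric(\nabla u,\nabla u)\,d\mu_g\ge0 .
\]
Take $u=j^{-1}\psi\sin(jx^1)$, where $x^1$ is any local coordinate and $\psi$ is supported in the chart, and let $j\to\infty$. We get $\int\psi^2\Ric(\nabla x^1,\nabla x^1)\,d\mu_g\ge0$. Hence $\Ric\ge0$ on $\Omega$.

It remains to check condition (4) of Theorem \ref{thm-Honda}, for which we follow \cite{DWWW}. Let $\Delta u=-\mu u$, and put $v=\sqrt{1+|\nabla u|^2}$. Then $|\nabla v|\le|\Hess u|$, so $v\in W^{1,2}(M)$ by \eqref{eq-hess}. On $\Omega$,
\[
v\Delta v+|\nabla v|^2=\tfrac12\Delta|\nabla u|^2\ge|\Hess u|^2-\mu|\nabla u|^2,
\]
and hence $\Delta v\ge-\mu v$. By the density of $C_c^\infty(\Omega)$, this inequality holds weakly on $M$. Moser iteration shows that $v$ is bounded, so $u$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
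By Theorems \ref{thm-hess} and \ref{thm-RCD}, $(M,d_g,\mu_g)$ is a compact $\RCD(0,n)$ space. By Mondino-Wei \cite[Theorem 1.3]{MW}, the universal cover of such a space is isomorphic, as a metric measure space, to $Z\times\R^k$ with $Z$ compact and $k\le n$. Since $Z$ is compact, deck transformations are products of an isometry of $\R^k$ and a measure preserving isometry of $Z$.

Suppose that $k<n$. Take $\Phi:\widehat M\to\mathbb S^n\subset\R^{n+1}$ of nonzero degree, constant outside a compact set, and $\epsilon$-Lipschitz for $d_g$, where $\epsilon\operatorname{diam}Z<\frac12$. We may assume that $\widehat M$ is connected. Lift $\Phi$ to $Z\times\R^k$ and average it over the fibers $Z\times\{y\}$. The result descends to a map $\overline\Phi:\widehat M\to\R^{n+1}$ which is within $\frac12$ of $\Phi$ and equals $\Phi$ outside a compact set. Thus $\overline\Phi/|\overline\Phi|$ has the same degree as $\Phi$. But its image is a Lipschitz image of $\R^k$, so it is not surjective. This is a contradiction.

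Hence $k=n$. As $Z$ is geodesic and $Z\times\R^n$ has Hausdorff dimension $n$, $Z$ is a point. So $(M,d_g)$ is isometric to a closed flat manifold. By the Myers-Steenrod theorem, the isometry is smooth on $\Omega$ and pulls the flat metric back to $g$. Pulling back the smooth structure gives the required extension. If $M=\T^n\#M_0$, then $b_1(M)\ge n$, and a closed flat $n$-manifold with this property is a torus.
\end{proof}

\section{Sharpness of the exponent}\label{sec-sharp}

We now prove Theorem \ref{thm-sharp}. We build a Cantor set $S_0$ of dimension close to $n-1$, and a supersolution $U$ of the conformal Laplacian which vanishes on $S_0$ almost linearly. The metric $U^{4/(n-2)}g_0$ shrinks a length $r$ near $S_0$ to roughly $r^{n/(n-2)}$. It turns out to be uniformly Euclidean, with a singular set of dimension close to $(n-1)\frac{n-2}n=D_n$. The notation of this section is independent of Section \ref{sec-rigid}.

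\subsection{A self-similar family of superharmonic functions}
Let $\Gamma(\rho)=1-\rho^{1-n}$. Choose $A=A(n)$ with $A(\Gamma(20)-\Gamma(10))>20n$, and put $B=A\Gamma(10)$. Let $\lambda>0$ be so small that
\[
20\lambda<1,\qquad A\lambda<1,\qquad B\lambda<\Gamma(10)-\Gamma(5).
\]
On $\R^n$ define
\[
\beta(y)=B\lambda+\begin{cases}\frac12(1-|y|^2),&|y|\le1,\\ \Gamma(|y|),&|y|\ge1.\end{cases}
\]
This function is continuous, and is smooth and strictly superharmonic off the unit sphere. It satisfies
\begin{equation}\label{eq-beta}
B\lambda\le\beta(y)\le\min\big\{2,\ B\lambda+n\big||y|-1\big|\big\}.
\end{equation}

Let $z_1,\dots,z_m$ be a maximal $5\lambda$-separated subset of the unit sphere. Then $m\le C(n)\lambda^{1-n}$. The similarities $\varphi_i(y)=z_i+\lambda y$ map $\overline B_2=\{|y|\le2\}$ to disjoint balls inside $B_2$. Let $S_0$ be their limit Cantor set. For a word $\omega=i_1\cdots i_l$ of length $|\omega|=l\geq 0$, put
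\[
\varphi_\omega=\varphi_{i_1}\circ\dots\circ\varphi_{i_l},\qquad
\beta_\omega=(A\lambda)^{|\omega|}\,\beta\circ\varphi_\omega^{-1}.
\]
For $|\omega|\ge1$, we regard $\beta_\omega$ as defined only on $E_\omega=\varphi_\omega(\overline B_{20})$. Note that $E_{\omega i}\subset\varphi_\omega(B_2)$, and that these domains form a locally finite family on $\R^n\setminus S_0$.

If $|y|=1$, there is an $i$ with $|y-z_i|\le5\lambda$, and then
\begin{equation}\label{eq-child}
\beta_i(y)\le A\lambda\big(B\lambda+\Gamma(5)\big)<B\lambda=\beta(y).
\end{equation}
If $y\in\partial E_i$, then by \eqref{eq-beta},
\begin{equation}\label{eq-parent}
\beta(y)\le(B+20n)\lambda<A\lambda\Gamma(20)<\beta_i(y).
\end{equation}
By self-similarity, the same comparisons hold between $\beta_\omega$ and $\beta_{\omega i}$, with the same ratios. So wherever a member of the family fails to be smooth or reaches the boundary of its domain, another member is smaller by a definite factor.

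The pieces $P_\omega=\varphi_\omega(\overline B_2)\setminus\bigcup_i\varphi_{\omega i}(B_2)$ cover $\overline B_2\setminus S_0$. Only domains $E_{\omega'}$ with $|\omega'|\le|\omega|+1$ meet $P_\omega$. Hence \eqref{eq-beta} gives
\begin{equation}\label{eq-size}
B\lambda(A\lambda)^{|\omega|+1}\le\min_{\omega'}\beta_{\omega'}\le2(A\lambda)^{|\omega|}\quad\text{on }P_\omega .
\end{equation}

\subsection{Proof of Theorem \ref{thm-sharp}}

\emph{Step 1. Supersolutions on $M$.}
Let $\mathsf L=-\frac{4(n-1)}{n-2}\Delta_{g_0}+\Sc_{g_0}$. For small $\ell>0$, let $\{x_j\}$ be a maximal $\ell$-separated subset of $M$, and let $s=\ell^{n/(n-1)}$, so that $s\ll\ell$. Transplant the family $\{\beta_\omega\}$ to each $x_j$ using the coordinates $y=s^{-1}\exp_{x_j}^{-1}$. The copy of $\beta$ itself is given the domain $\overline B_{2\ell}(x_j)$. These domains cover $M$. Denote by $S_0^M$ the union of the copies of $S_0$.

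If $\ell$ is small, every function $u$ in the resulting family satisfies $\mathsf Lu>u$ where it is smooth. For a copy of $\beta$, write $r=d_{g_0}(\,\cdot\,,x_j)$. Then $u\le2$, and
\[
-\Delta_{g_0}u=s^{n-1}\big((n-1)r^{-n-1}+O(r^{1-n})\big)\ge c/\ell\qquad\text{for }s<r\le2\ell,
\]
while $-\Delta_{g_0}u\ge c/s^2$ for $r<s$. For $|\omega|\ge1$, rescale $E_\omega$ to $\overline B_{20}$. The rescaled metrics tend to the Euclidean metric in $C^2$ as $s\to0$, uniformly in $j$ and $\omega$. On either side of the unit sphere in $\overline B_{20}$, the function $\beta$ is bounded in $C^2$ and its Laplacian has a negative upper bound. This proves the claim.

Fix such an $\ell$. A point of $\partial B_{2\ell}(x_j)$ lies within $\ell$ of another center, whose copy of $\beta$ is strictly smaller there. Combining this with \eqref{eq-child} and \eqref{eq-parent}, we find $\eta>0$ with the following property. At every point where a member $u$ of the family is not smooth, or which lies on the boundary of its domain, another member is defined in a neighborhood and has value at most $e^{-3\eta}u$.

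\smallskip\noindent\emph{Step 2. Gluing.}
We use the regularized minimum
\[
m_\eta(v_1,\dots,v_k)=\int_{\R^k}\min_i(v_i+\xi_i)\prod_i\vartheta(\xi_i)\,d\xi ,
\]
where $\vartheta$ is a smooth even probability density supported in $[-\eta,\eta]$; compare \cite[Lemma I.5.18]{Dem}. It is smooth, symmetric and concave, and lies within $\eta$ of the minimum. Its partial derivatives are nonnegative and sum to one. It does not change when we delete a variable that exceeds another by $2\eta$.

At a point of $M\setminus S_0^M$, define $\log U$ to be $m_\eta$ of the logarithms of the finitely many members defined there. By Step 1, near each point we may delete all members which are not smooth in a neighborhood of that point. So $U$ is smooth. For $v=\log u$, the inequality $\mathsf Lu>u$ reads
\[
\Delta v+|\nabla v|^2<\tfrac{n-2}{4(n-1)}(\Sc_{g_0}-1).
\]
It is preserved by $m_\eta$, because $m_\eta$ is concave and $|\nabla v|^2$ is convex in $\nabla v$. Thus $\mathsf LU>U$. Since $U$ is bounded, the metric
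\[
g_1=U^{\frac4{n-2}}g_0\quad\text{on }M\setminus S_0^M
\]
has scalar curvature bounded below by a positive constant. By \eqref{eq-size}, $U$ is comparable to $(A\lambda)^{|\omega|}$ on each copy of $P_\omega$, uniformly in $\omega$. It is comparable to $1$ outside the balls $B_{2s}(x_j)$.

\smallskip\noindent\emph{Step 3. A change of coordinates.}
Put
\[
\kappa=\lambda(A\lambda)^{\frac2{n-2}}<\lambda,\qquad\psi_i(y)=z_i+\kappa y .
\]
Define the compositions $\psi_\omega$, the pieces $P'_\omega$ and the Cantor set $S_1$ as before, with $\psi_i$ in place of $\varphi_i$. Stretching radially about each $z_i$ gives a diffeomorphism $J_0:P'_\emptyset\to P_\emptyset$ which is the identity near $\partial B_2$ and equals $\varphi_i\circ\psi_i^{-1}$ near $\psi_i(\partial B_2)$. Define $J=\varphi_\omega\circ J_0\circ\psi_\omega^{-1}$ on $P'_\omega$, and let $J$ be the identity outside $B_2$. These maps agree near the common boundaries, and give a diffeomorphism $\R^n\setminus S_1\to\R^n\setminus S_0$. On $P'_\omega$, it multiplies lengths by a factor comparable to $(\lambda/\kappa)^{|\omega|}$.

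Perform this construction at each $x_j$. We obtain a diffeomorphism $J:M\setminus S\to M\setminus S_0^M$, where $S$ is a finite disjoint union of copies of $S_1$, hence a Cantor set. On each copy of $P_\omega$, the length factor $U^{2/(n-2)}$ is comparable to $(\kappa/\lambda)^{|\omega|}$. The two factors cancel, so $g=J^*g_1$ is uniformly Euclidean. After scaling, $\Sc_g\ge1$ on $M\setminus S$.

Finally, $S_1$ is self-similar with disjoint pieces. Its Hausdorff, Minkowski and Assouad dimensions are therefore all equal to
\[
\frac{\log m}{\log(1/\kappa)}\le\frac{(n-1)\log(1/\lambda)+\log C(n)}{\frac n{n-2}\log(1/\lambda)-\frac2{n-2}\log A}.
\]
As $\lambda\to0$, the right side tends to $\frac{(n-1)(n-2)}n=D_n$. \qed

\begin{rmrk}
The construction also applies to $\R^n$ with a single center. Replace the function $\beta_\emptyset$ by $B\lambda+1-|y|^{2-n}$ on $\{|y|\ge1\}$, and leave the others unchanged. Inequalities \eqref{eq-beta}--\eqref{eq-size} persist, and all the functions are superharmonic where smooth. The result is a uniformly Euclidean metric on $\R^n$ with $\Sc\ge0$ off $S_1$, which outside a compact set is a Schwarzschild metric of negative mass. Thus the exponent $n-3+\frac2n$ in the positive mass inequality of \cite{KWW} cannot be increased either.
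\end{rmrk}

\appendix
\section{Proof of Lemmas \ref{lem-graph}, \ref{lem-solve} and \ref{lem-linear}}\label{sec-app}

Let $\Sigma\subset(M\times\R,\gamma+dz^2)$ be the graph of $t$, with unit normal $\nu=(\nabla t,-1)/W$. If $H_0$ is its mean curvature, then $H=H_0+\partial_\nu\phi$. Put
\[
\Theta=1/W,\qquad\cD=\Delta_\Sigma+\langle\nabla^\Sigma\phi,\nabla^\Sigma\,\cdot\,\rangle,\qquad\Ric_\phi=\Ric-\Hess\phi .
\]
Under a normal variation with speed $v$, the derivative of $H$ is $-\cD v-(|A|^2+\Ric_\phi(\nu,\nu))v$. The Killing field $-\partial_z$ preserves $\phi$, and has normal part $\Theta\nu$ and tangential part $-\nabla^\Sigma t$. Since $\langle\nabla^\Sigma t,\nabla^\Sigma H\rangle=W^{-2}\langle\nabla t,\nabla H\rangle$, we obtain
\begin{equation}\label{eq-Jacobi}
-\frac{\cD\Theta}\Theta=|A|^2+\Ric_\phi(\nu,\nu)+\frac1W\langle\nabla H,\nabla t\rangle .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem-graph}]
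The Gauss equation and $\Delta_\Sigma\phi=\Delta\phi-\Hess\phi(\nu,\nu)-H_0\partial_\nu\phi$ give
\[
P(\gamma_t,\phi)=P(\gamma,\phi)-2\Ric_\phi(\nu,\nu)+H^2-|A|^2 .
\]
Moreover $P(\gamma_t,\phi+\log\Theta)=P(\gamma_t,\phi)-2\cD\Theta/\Theta+|\nabla^\Sigma\log\Theta|^2$. By \eqref{eq-Jacobi},
\[
P(\gamma_t,\phi_t)=P(\gamma,\phi)+\cE[t]+|\nabla^\Sigma\log\Theta|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-solve}]
The maximum principle gives $\min k\le\Psi(t)\le\max k$ for any solution, which proves (1). At a minimum of $\Theta$, \eqref{eq-Jacobi} gives $\Psi'(t)|\nabla t|^2/W\le C+|\nabla k|$. So $\nabla t$ is bounded a priori, and higher estimates follow from \cite[Chapters 6 and 13]{GT}. The linearized operator is invertible because $\Psi'>0$. Existence follows by the continuity method, applied to $\tau k$ for $0\le\tau\le1$.

For (2), let $\rho=d_\gamma(x,\,\cdot\,)$ and $v=\sqrt{r^2-\rho^2}$. As $v$ has infinite slope at $\rho=r$, the minimum of $t-v$ on the closed ball is attained at an interior point $y$. There
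\[
\Psi(t)-k=H[t]\ge H[v]=-r^{-1}e^{-\phi}\dv(e^\phi\rho\nabla\rho)\ge-C(\gamma,\phi,r).
\]
Since $t(x)\ge t(y)+r-v(y)\ge t(y)$, assertion (2) follows.

For (3), volumes and areas are measured with $g_0$ or $g_0+dz^2$, and $c,C$ depend only on $g_0$ and $\Lambda_1$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,s]$ and $\chi=1$ on $[2s,\infty)$. Multiply \eqref{eq-pmc} by $\zeta\chi(t)e^\phi$ and integrate by parts. The term containing $\chi'$ has a favorable sign, so
\begin{equation}\label{eq-flux}
s\,\operatorname{vol}\big(B_r(x)\cap\{t>2s\}\big)\le C\int_M|\nabla\zeta|_{g_0}d\mu_{g_0}<Cc_1sr^n .
\end{equation}

Suppose that $t(x)>3s$. Let $E=\{(y,z):z<t(y)\}$, and for $\rho\le r$ let $\mathcal B_\rho$ be the ball of radius $\rho$ about $(x,t(x))$. On $E\cap\mathcal B_\rho$ we have $t(y)>z>2s$. So the unit vector field $(-\nabla t,1)/W$, which is the outer normal of $E$ along $\Sigma$, has weighted divergence $k-\Psi(t)<0$ there. With $\mathsf v(\rho)=\operatorname{vol}(E\cap\mathcal B_\rho)$, the divergence theorem gives, for a.e.\ $\rho$,
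\[
\operatorname{area}(\Sigma\cap\mathcal B_\rho)\le C\operatorname{area}(E\cap\partial\mathcal B_\rho)=C\mathsf v'(\rho).
\]
For small $c_1$, the isoperimetric inequality yields $\mathsf v^{n/(n+1)}\le C\mathsf v'$. Since $\mathsf v>0$ on $(0,r]$, we get $\mathsf v(r)\ge cr^{n+1}$. Projecting to $M$, we find $\operatorname{vol}(B_r(x)\cap\{t>2s\})\ge cr^n/2$. This contradicts \eqref{eq-flux} if $c_1$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-linear}]
We first bound the gradient by the method of Korevaar \cite{Kor}, dropping the index $j$. Fix a ball $B\Subset\Omega$ and a smaller concentric ball $B'$. Choose $\epsilon>0$ and $v\in C^\infty(\overline B)$ such that $v\le-2\epsilon$ on $\partial B$, $v\ge2\epsilon$ on $B'$, and $|\nabla v|_g<\frac18$. For large $j$ we have $|t|<\epsilon$ and $|\nabla v|_\gamma\le\frac14$ on $\overline B$.

Put $\xi=t+v$ and $\eta=e^{\alpha\xi}-1$, where $\alpha>0$. Since $H$ is bounded and $\xi$ is the restriction of $z+v$ to $\Sigma$, we have $|\cD\xi|\le C$. By \eqref{eq-Jacobi} and the equation, $\cD\Theta\le C\Theta$. The function $\eta/\Theta$ has a positive maximum at an interior point of $B$. At that point $\cD\eta\le\eta\,\cD\Theta/\Theta\le C\eta$, and hence
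\[
\alpha^2|\nabla^\Sigma\xi|^2\le C(\alpha+1).
\]
For a fixed large $\alpha$, this forces $|\nabla^\Sigma\xi|\le\frac14$, so that $1-W^{-2}=|\nabla^\Sigma t|^2\le\frac14$ at that point. It follows that $W\le C$ on $B'$.

The equation is therefore locally uniformly elliptic, and the $t_j$ are bounded in $C^\infty_{\rm loc}(\Omega)$. Thus $t_j\to0$ and $W_j\to1$ smoothly on compact sets. The bounded functions $t_j/s_j$ solve the linear equations
\[
e^{-\phi_j}\dv_{\gamma_j}\big(e^{\phi_j}W_j^{-1}\nabla(t_j/s_j)\big)=t_j/s_j-q .
\]
So every subsequence has a further subsequence converging in $C^\infty_{\rm loc}(\Omega)$ to a bounded solution of $\Delta u=u-q$ on $\Omega$.

The function $(1-\Delta)^{-1}q$ is another bounded solution. Their difference $y$ satisfies $\Delta y=y$ on $\Omega$, and so $\int\zeta^2y^2\le\int y^2|\nabla\zeta|^2$ for all $\zeta\in C_c^\infty(\Omega)$. Lemma \ref{lem-cutoff} gives $y=0$.
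\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} G. Antonelli and G. Sz\'ekelyhidi, \emph{Removability of non-isolated singularities for Einstein metrics and RCD spaces}, arXiv:2609.01464.

\bibitem{Bi} Y. Bi, \emph{A note on the cube inequality}, arXiv:2610.28390.

\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, preprint, 2026.

\bibitem{CFZ} S. Cecchini, G. Frenck and R. Zeidler, \emph{Positive scalar curvature with point singularities}, arXiv:2407.20163.

\bibitem{DWWW} X. Dai, C. Wang, L. Wang and G. Wei, \emph{Singular metrics with nonnegative scalar curvature and RCD}, arXiv:2412.09185.

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

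\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Gro} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, World Scientific, 2023, 1--514.

\bibitem{GL80} M. Gromov and H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. 111 (1980), 209--230.

\bibitem{GL83} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983), 83--196.

\bibitem{Honda} S. Honda, \emph{Bakry-\'Emery conditions on almost smooth metric measure spaces}, Anal. Geom. Metr. Spaces 6 (2018), 129--145.

\bibitem{HS} S. Honda and S. Sun, \emph{From almost smooth spaces to RCD spaces}, arXiv:2502.20998.

\bibitem{KWW} M. Khuri, J. Wang and J. Wang, \emph{Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities}, arXiv:2606.23529.

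\bibitem{Kor} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45, Part 2 (1986), 81--89.

\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, \emph{The positive mass theorem with arbitrary ends}, J. Differential Geom. 128 (2024), 257--293.

\bibitem{LM} C. Li and C. Mantoulidis, \emph{Positive scalar curvature with skeleton singularities}, Math. Ann. 374 (2019), 99--131.

\bibitem{LSW} W. Littman, G. Stampacchia and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.

\bibitem{MW} A. Mondino and G. Wei, \emph{On the universal cover and the fundamental group of an $RCD^*(K,N)$-space}, J. Reine Angew. Math. 753 (2019), 211--237.

\bibitem{OAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, 2026, github.com/openai/math.

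\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992), 417--450.

\bibitem{SY79} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979), 159--183.

\bibitem{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981), 231--260.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Singular K\"ahler-Einstein metrics and RCD spaces}, preprint, 2024.

\bibitem{WZ} G. Wang and Y. Zhang, \emph{Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.

\bibitem{WWX} J. Wang, J. Wang and Z. Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.

\bibitem{WZhu} Z. Wang and J. Zhu, \emph{Uniform positive scalar curvature from supercritical quadratic decay}, arXiv:2610.05933.

\end{thebibliography}

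\end{document}
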